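\documentclass{article}
\usepackage{amsmath, amssymb, amsthm, hyperref, enumerate}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\gen}{\mathsf{g}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Mixing and equidistribution of circles on translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the geodesic flow on every translation surface is mixing relative to its conserved direction. Consequently, on any rational-angled billiard table, every absolutely continuous distribution of unit-speed particles converges to equilibrium, and the wave front emitted from a point equidistributes, in mean square over that point. No exceptional times or surfaces are removed. These results come from a statement about the directional flows, none of which is mixing: modulo functions on the maximal torus factor, their correlations at time $t$ tend to zero in $L^1$ of the direction. The proof follows approximate eigenfunctions under renormalization, and combines an inverse theorem for convolutions with subharmonicity of the Hodge norm.
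\end{abstract}

\tableofcontents

\section{Introduction}

Put a cloud of non-interacting particles, all of unit speed, on a polygonal billiard table. One expects the cloud to spread evenly over the table and to stay spread out. Similarly, one expects the wave front from a flash of light in a mirrored room to eventually light all parts of the room equally. On a square table both statements follow from the decay of Bessel functions. On most other tables the corners cut the front into more and more arcs, and nothing obvious prevents these arcs from reassembling at some very late time.

If the angles of the table are rational multiples of $\pi$, unfolding \cite{ZK} turns the billiard into the straight line flow on a translation surface. The direction of motion is then conserved, and Kerckhoff-Masur-Smillie \cite{KMS} proved that the flow in almost every direction is uniquely ergodic. This gives equidistribution after averaging over time. It underlies Dozier's theorem \cite{Doz} that corner-to-corner trajectories equidistribute, in which each trajectory is averaged along its length. It gives no information at an individual time. In fact no directional flow is mixing \cite{Kat}, so in every direction there are arbitrarily late times at which some cloud partly reassembles.

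We show that these times never line up across a positive proportion of directions, apart from an explicit contribution from torus factors. This gives convergence to equilibrium, along all times, on every rational table.

\subsection{Basic definitions.}
Throughout, $X$ is a connected translation surface of area one and genus $\gen$, with $1$-form $dx+i\,dy$ and singular set $\Sigma$. Integrals over $X$, the inner product $\ip{\cdot}{\cdot}$ and the norm $\|\cdot\|$ refer to area. For $v\in\R^2$ we write $p+v$ for the endpoint of the straight segment from $p$ with holonomy $v$. It is defined for almost every $p$, and $p\mapsto p+v$ preserves area. The \emph{directional flow} is $\phi_t^\theta(p)=p+t(\cos\theta,\sin\theta)$, and the \emph{geodesic flow} on $X\times S^1$ is $\phi_t(p,\theta)=(\phi^\theta_tp,\theta)$.

If all periods of a form $\xi=a\,dx+b\,dy$ lie in $2\pi\Z$, then $e^{i\int\xi}$ is a function on $X$, well defined up to a constant factor. It is an eigenfunction of every directional flow. Let $\cE\subset L^2(X)$ be the closed span of these functions. The forms $\xi$ make up a discrete group of rank $0$, $1$ or $2$. Accordingly, $\cE$ consists of the functions pulled back from a point, a circle or a torus, which we call the \emph{maximal torus factor} of $X$.

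\subsection{Main results.}

\begin{thm}[Mixing]\label{thm:mix}
For every translation surface $X$ and all $F_1,F_2\in L^2(X\times S^1)$,
$$\lim_{t\to\infty}\int_{S^1}\int_X (F_1\circ\phi_t)\,F_2\,dp\,d\theta=\int_{S^1}\Big(\int_XF_1\,dp\Big)\Big(\int_XF_2\,dp\Big)d\theta.$$
\end{thm}

For a rational billiard table, this says that every absolutely continuous distribution of positions and unit velocities converges weakly as $t\to\infty$. In the limit the position is uniform and independent of the direction, and the law of the direction is the initial one averaged over the finite reflection group of the table.

\begin{thm}[Circles]\label{thm:circ}
For every translation surface $X$, arc $I\subset S^1$ and $f\in L^2(X)$,
$$\lim_{t\to\infty}\int_X\Big|\frac1{|I|}\int_If(\phi^\theta_tp)\,d\theta-\int_Xf\Big|^2dp=0.$$
\end{thm}

The convergence here is in mean square over the center $p$. We do not prove it for each individual center (see Question \ref{q:center}). Both theorems follow from the next one.

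\begin{thm}\label{thm:main}
For every translation surface $X$, every $f\in\cE^\perp$ and every $h\in L^2(X)$,
$$\lim_{t\to\infty}\int_{S^1}\big|\ip{f\circ\phi_t^\theta}{h}\big|\,d\theta=0.$$
\end{thm}

\begin{rmk}
The hypothesis on $f$ is necessary, as $f=h=e^{i\int\xi}$ shows. Suppose that $\cE$ contains only constants. Then every sequence $t_n\to\infty$ has a subsequence along which almost every directional flow is mixing, although by \cite{Kat} none of them is mixing along all times. Averaging Theorem \ref{thm:main} over $t$ recovers the theorem of Arana-Herrera, Chaika and Forni \cite{ACF} that such a surface is weakly mixing in almost every direction. We do not use that theorem.
\end{rmk}

\begin{rmk}
Let $\eta_R$ be the law of a uniformly chosen unit tangent vector to a uniformly chosen saddle connection of length at most $R$. By \cite[Theorem 1.3 and Section 4]{Doz}, every weak limit of $\eta_R$ is the product of area with a measure of bounded density on $S^1$. Theorem \ref{thm:mix} applies to such a limit. So, letting first $R\to\infty$ along the subsequence and then $t\to\infty$, two points lying a distance $t$ apart along a random saddle connection become independent.
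\end{rmk}

\subsection{Large values and separation.}
We derive Theorem \ref{thm:main} from two estimates. The theorem is empty in genus one, so assume $\gen\ge2$. We describe directions by vectors $(r,1)$ with $r\in[0,1]$, and put
$$C_r(\tau)=\ip{f(\,\cdot+\tau(r,1))}{f}.$$

\begin{thm}[Large values]\label{thm:large}
Let $f\in\cE^\perp$ be Lipschitz and let $\eta,\delta>0$. As $T\to\infty$, the measure of the set of $r\in[0,1]$ for which $\{|\tau|\le T:|C_r(\tau)|>\eta\}$ cannot be covered by $T^\delta$ unit intervals tends to zero.
\end{thm}

For $s\ge0$, let $X_{s,r}$ be the surface $X$ with the new flat coordinates
$$x_{s,r}=2^s(x-ry),\qquad y_s=2^{-s}y.$$
For fixed $r$ this is an orbit of the Teichm\"uller flow $g_s=\operatorname{diag}(2^s,2^{-s})$. We call $s$ the \emph{level}. Let $\|\cdot\|_{s,r}$ be the Hodge norm of $X_{s,r}$ on $H=H^1(X,\R)$, that is, the $L^2$ norm of the harmonic representative. We use the same notation for the dual norm on homology and for the induced norms on exterior powers.

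\begin{thm}[Separation]\label{thm:sep}
For every $\epsilon>0$ there is $\delta>0$ such that, for each large integer $T$, some integer $L\in[\delta T,T/10]$ has the following property. Put $S=T-L$. For all $r\in[0,1]$ outside a set of measure $\epsilon$, every $\gamma\in H_1(X,\Z)$ with $|\int_\gamma dy|\le1$ and $\|\gamma\|_{S,r}\le2^{3L/2}$ satisfies
$$\Big|\int_\gamma dx_{S,r}\Big|\le2^{-L/2}\|\gamma\|_{S,r}.$$
\end{thm}

The first estimate says that very few times are bad. The second will show that trajectories of equal length in nearby directions end at many different heights, so that few of them can meet the bad times.

\begin{proof}[Proof of Theorem \ref{thm:mix} (assuming Theorem \ref{thm:main})]
By density we may take $F_1=f(p)a(\theta)$ and $F_2=\overline{h(p)}b(\theta)$, with $a,b$ bounded. We may also assume that $f$ is constant, lies in $\cE^\perp$, or equals $e^{i\int\xi}$ with $\xi\ne0$. The first case is trivial, and the second is Theorem \ref{thm:main}. In the third, the integral equals $\ip fh\int a\,b\,e^{it\xi(\cos\theta,\sin\theta)}d\theta$, which tends to zero by the Riemann-Lebesgue lemma.
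\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:circ} (assuming Theorem \ref{thm:main})]
We may assume that $f$ is Lipschitz. The functions $M_t=|I|^{-1}\int_If\circ\phi_t^\theta\,d\theta$ are uniformly bounded, and they converge weakly to $\int f$ by Theorem \ref{thm:mix}. It remains to show that they are precompact in $L^2$, for which we use velocity averaging \cite{GLPS}.

Let $\rho$ be a smooth cutoff in a flat chart and put $v(p,\theta)=\rho(p)f(\phi_t^\theta p)$. Both $v$ and its derivative in the direction $\vec\theta=(\cos\theta,\sin\theta)$ are bounded independently of $t$. Taking Fourier transforms in $p$ gives
$$\Big|\int_I\hat v(\zeta,\theta)d\theta\Big|^2\le\int\frac{d\theta}{1+(\zeta\cdot\vec\theta)^2}\int\big(1+(\zeta\cdot\vec\theta)^2\big)|\hat v|^2d\theta .$$
The first factor is $O((1+|\zeta|)^{-1})$. Hence $\rho M_t$ is bounded in $H^{1/2}$, and precompactness follows.
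\end{proof}

\subsection{Analogy with hyperbolic surfaces.}
On a closed hyperbolic surface the geodesic flow is mixing, and both closed geodesics and large circles equidistribute \cite{Bow,Mar}. Dozier's theorem is the flat counterpart of the statement about closed geodesics. Theorems \ref{thm:mix} and \ref{thm:circ} are counterparts of the other two. In the hyperbolic case a large circle is close to a single long horocycle. A circle of radius $t$ on $X$ consists of about $t^2$ arcs of typical length $1/t$, so the hyperbolic argument is not available.

\subsection{Previous work.}
Chaika and Hubert \cite{CH} proved that, for almost every surface in each Teichm\"uller disc, circles equidistribute along a set of radii of density one. Weak mixing in almost every direction gives the conclusion of Theorem \ref{thm:mix} along a set of times of density one. It was proved by Avila and Forni \cite{AF} for almost every surface, by Avila and Delecroix \cite{AD} for non-arithmetic Veech surfaces, and in \cite{ACF} for all surfaces without a circle factor. Bufetov and Solomyak \cite{BS} and Forni \cite{For22} obtained polynomial rates for typical surfaces. All these results average over time or discard some times. We know of no surface of genus at least two for which Theorem \ref{thm:mix} was previously established.

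Several of our ideas have earlier sources. The link between eigenvalues and integral cohomology classes is Veech's criterion \cite{Vee}, and Lemma \ref{lem:veech} is a variant of its quantitative forms in \cite{BS,For22}. Using the growth of the Kontsevich-Zorich cocycle to escape from integral classes goes back to \cite{AF}. Flattening of convolutions is a known route to Fourier decay for fractal measures; see for instance \cite{BKS}. The main new steps are Lemma \ref{lem:transport}, which avoids any Diophantine hypothesis on $X$, and the use of Theorem \ref{thm:sep} to treat a single time.

\subsection{Outline.}
\begin{itemize}
\item Section \ref{sec:large} states Proposition \ref{prop:split}, the main technical result, and deduces Theorem \ref{thm:large} from it.
\item Section \ref{sec:sep} proves Theorem \ref{thm:sep}. It is independent of Section \ref{sec:large}.
\item Section \ref{sec:main} combines the two estimates to prove Theorem \ref{thm:main}.
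\item Section \ref{sec:split} proves Proposition \ref{prop:split}.
\item Section \ref{sec:open} lists some open questions.
\end{itemize}

\section{Proof of Theorem \ref{thm:large} (Large values)}\label{sec:large}

Fix a Lipschitz function $f\in\cE^\perp$ with $\|f\|_\infty\le1$. Its spectral measures $\sigma_r$ are defined by $C_r(\tau)=\int e^{i\lambda\tau}d\sigma_r(\lambda)$. They have mass at most one and uniformly bounded second moments.

For a finite measure $\sigma$ on $\R$ and $k\in\Z$, put
$$P_k(\lambda)=\int\frac{d\sigma(\lambda')}{1+4^k(\lambda-\lambda')^2},\qquad A_k(\sigma,c_0)=\{\lambda:P_{k+1}(\lambda)>(1-c_0)P_k(\lambda)\}.$$
The quantity $P_k(\lambda)$ decreases with $k$. On an interval $Q$ of length $2^{-k}$ it varies by a factor of at most $3$, and
\begin{equation}\label{eq:mass}
\sigma(Q)\le2P_k(\lambda)\qquad\text{for every }\lambda\in Q.
\end{equation}
The set $A_k$ is where $\sigma$ looks like an atom at scale $2^{-k}$. The next proposition says that this is rare.

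\begin{prop}\label{prop:split}
For every $\epsilon>0$ there is $c_0>0$ such that
$$\limsup_{N\to\infty}\frac1N\sum_{k=0}^{N-1}\int_0^1\sigma_r\big(A_k(\sigma_r,c_0)\big)\,dr\le\epsilon.$$
\end{prop}

We also need part of Shmerkin's inverse theorem. A \emph{$2^{-m}$-measure} is a probability measure on $2^{-m}\Z/\Z$, and $\|\mu\|_2^2=\sum_x\mu(x)^2$.

\begin{thm}[{\cite[Theorem 2.1]{Shm}}]\label{thm:shm}
Given $\epsilon>0$ and $D_0$, there are $D\ge D_0$ and $\epsilon'>0$ such that the following holds for all large $\ell$, with $m=\ell D$. Let $\mu,\nu$ be $2^{-m}$-measures with $\|\mu*\nu\|_2\ge2^{-\epsilon'm}\|\mu\|_2$. After translating $\nu$ by a multiple of $2^{-m}$, there are a set $B$ with $\nu(B)\ge2^{-\epsilon m}$ and a set $\mathcal S\subset\{0,\dots,\ell-1\}$ with
$$D|\mathcal S|\le\log_2\|\mu\|_2^{-2}+\epsilon m,$$
such that for $i\notin\mathcal S$, each dyadic interval of length $2^{-iD}$ has at most one dyadic subinterval of length $2^{-(i+1)D}$ that meets $B$.
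\end{thm}

\begin{lemma}\label{lem:flat}
Given $\delta,\eta,c_0\in(0,1)$ and $\Lambda\ge1$, there is $N_0$ such that the following holds for all large $N$. Let $\sigma$ have mass at most one. Let $E\subset[-\Lambda,\Lambda]$ be a Borel set, each point of which lies in $A_k(\sigma,c_0)$ for at most $\delta N/8$ values of $k\in[0,N)$. Then
$$\Big\{|\tau|\le2^{N-N_0}:\Big|\int_Ee^{i\lambda\tau}d\sigma\Big|>\eta\Big\}$$
can be covered by $2^{3\delta N/4}$ unit intervals.
\end{lemma}

\begin{proof}
We may assume $\sigma(E)>\eta$. Take $D,\epsilon'$ from Theorem \ref{thm:shm}, with $\epsilon=c_0\delta/32$ and with $D_0$ large in terms of $c_0\delta$. Fix an integer $p$ with $2^p\ge100\Lambda/\eta$, and let $m=\ell D$ be the largest multiple of $D$ with $m-p\le N$. Normalize $\sigma|_E$, push it to $\R/\Z$ by $\lambda\mapsto2^{-p}\lambda$, and round down to obtain a $2^{-m}$-measure $\nu$. We claim that for every $2^{-m}$-measure $\mu$,
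\begin{equation}\label{eq:flat}
\|\mu\|_2^2\ge2^{-(1-\delta/2)m}\quad\Longrightarrow\quad\|\mu*\nu\|_2<2^{-\epsilon'm}\|\mu\|_2.
\end{equation}

Suppose not, and take $B,\mathcal S$ from Theorem \ref{thm:shm}. Then $D(\ell-|\mathcal S|)\ge\delta m/3$. Let $\tilde B\subset E$ be the preimage of $B$, so that $\sigma(\tilde B)\ge\eta2^{-\epsilon m}$. The dyadic intervals pull back to nested partitions of $\R$, the $i$th into intervals of length $2^{-k_i}$, where $k_i=iD-p$. For $Q$ in the $i$th partition put $P(Q)=\sup_QP_{k_i}$. Summing the kernels over the children $Q'$ of $Q$ gives
$$\sum_{Q'\subset Q}P(Q')\le C\,P(Q),$$
where $C\geq3$ is absolute.

Let $n_i(\lambda)$ be the number of $k\in[k_i,k_{i+1})$ with $\lambda\notin A_k$. For $Q'$ in the $(i+1)$st partition meeting $\tilde B$, let $n(Q')$ be the maximum of $n_i$ on $Q'\cap\tilde B$. Then $P(Q')\le3\cdot2^{-c_0n(Q')}P(Q)$, where $Q$ is the parent of $Q'$. If $i\notin\mathcal S$, then $Q'$ is the only child of $Q$ that meets $\tilde B$.

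Give each interval meeting $\tilde B$ the weight $w=\prod2^{c_0n(Q')}$. The product is over those of its ancestors $Q'$, itself included, that lie in an $(i+1)$st partition with $i\notin\mathcal S$. The two inequalities above show that $\sum w(Q)P(Q)$, taken over intervals meeting $\tilde B$, grows by a factor of at most $C$ from each partition to the next. It starts at no more than $2$. In the last partition, every weight is at least $2^{c_0(\delta m/3-\delta N/8-p)}\ge2^{c_0\delta m/8}$. By \eqref{eq:mass},
$$\eta2^{-c_0\delta m/32}\le\sigma(\tilde B)\le4C^{m/D}2^{-c_0\delta m/8}.$$
This is false when $D_0$ and $N$ are large, which proves \eqref{eq:flat}.

Convolution does not increase $\|\cdot\|_2$. So \eqref{eq:flat} gives $\|\nu^{*q}\|_2^2\le2^{-(1-\delta/2)m}$ for $q=\lceil1/\epsilon'\rceil+1$. By Parseval's identity, at most $(2/\eta)^{2q}2^{\delta m/2}$ residues $a\in\Z/2^m\Z$ have $|\hat\nu(a)|\ge\eta/2$. Finally, let $\tau$ be in the set of the lemma, and let $a$ be the integer nearest to $2^p\tau/2\pi$. If $N_0$ is large, then $|a|<2^{m-1}$, and rounding $\tau$ and $\lambda$ changes $\lambda\tau$ by less than $\eta/2$. Hence $a$ is one of these residues.
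\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large} (assuming Proposition \ref{prop:split})]
We may assume $\eta,\delta<1$. Choose $\Lambda$ with $\sigma_r(|\lambda|>\Lambda)\le\eta/4$ for all $r$. Given $\epsilon>0$, take $c_0$ from Proposition \ref{prop:split}. Let $E_r$ be the set of $\lambda\in[-\Lambda,\Lambda]$ that lie in $A_k(\sigma_r,c_0)$ for at most $\delta N/8$ values of $k\in[0,N)$.

By Markov's inequality, for large $N$ we have $\sigma_r(\R\setminus E_r)\le\eta/2$ for all $r$ outside a set of measure $O(\epsilon/\delta\eta)$. For these $r$, apply Lemma \ref{lem:flat} with $\eta/2$ in place of $\eta$ and with $N=\lceil\log_2T\rceil+N_0$. Since $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm:sep} (Separation)}\label{sec:sep}

Identify $(s,r)$ with the point $r+i4^{-s}$ of the upper half-plane, which parametrizes the Teichm\"uller disc of $X$. The symbols $\nabla$ and $\Delta$ refer to the hyperbolic metric. We use the following standard facts.

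\begin{enumerate}[(F1)]
\item For every $\epsilon>0$ there is a compact subset $\cK$ of the stratum such that $|\{r\in[0,1]:X_{s,r}\notin\cK\}|\le\epsilon$ for all $s\ge0$. This follows from \cite[Theorem 5.2]{EM01} or \cite[Proposition 2.1]{Doz}. Those results concern rotations of $X$, but a shear is a rotation followed by a lower triangular matrix, and the latter stays bounded under conjugation by $g_s$.

\item We have $\|v\|_{s,r}\le2^{|s-s'|}\|v\|_{s',r}$ for $v\in H$. For nonzero $w$ in an exterior power of $H$ or of its dual, $|\nabla\log\|w\||$ is bounded in terms of $\gen$.

\item For such $w$, the function $\log\|w\|$ is subharmonic. Indeed, it is convex along geodesics of the Siegel space, being the logarithm of a sum of exponentials, and the period map is holomorphic and hence harmonic. For $v\in H$, Forni's variational formulas \cite{For02} give $\Delta\log\|v\|\ge c|\nabla\log\|v\||^2$ with $c>0$.

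\item Let $\cK$ be compact and $X_{s,r}\in\cK$. Each $v\in H$ has a smooth closed representative $\alpha_v$ that depends linearly on $v$, vanishes near $\Sigma$, and has $C^1$ norm at most $C_\cK\|v\|_{s,r}$ in the flat coordinates of $X_{s,r}$. In particular the Hodge norm of a closed curve is at most $C_\cK$ times its length. Also, nonzero integral multivectors have norm at least $1/C_\cK$.
\end{enumerate}

The next lemma says that a subharmonic function rarely falls along a vertical line. It will be used again in Section \ref{sec:split}.

\begin{lemma}\label{lem:LD}
Given $A,\delta>0$, there are $C,c>0$ with the following property. Let $u$ be smooth with $|\nabla u|\le A$ and $\Delta u\ge\chi$, where $\chi$ is $A$-Lipschitz and $0\le\chi\le A$. Then for integers $0\le j\le k$ and every dyadic interval $I$ of length $4^{-j}$,
$$\Big|\Big\{r\in I:u(k,r)-u(j,r)\le\int_j^k\chi(s,r)\,ds-\delta(k-j)\Big\}\Big|\le C2^{-c(k-j)}|I|.$$
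\end{lemma}

\begin{proof}
Let $U(y)$ and $\bar\chi(y)$ be the averages of $u(r+iy)$ and $\chi(r+iy)$ over $r\in I$, and put $y_0=|I|$. Then $|U'(y_0)|\le A/y_0$ and $U''(y)\ge\bar\chi(y)/y^2-2A/(y_0y)$. Taylor's formula gives, for $y\le y_0$,
$$U(y)-U(y_0)\ge-3A+\int_y^{y_0}(y'-y)\frac{\bar\chi(y')}{y'^2}dy'\ge-4A+\int_y^{y_0}\bar\chi(y')\frac{dy'}{y'}.$$
Thus the average over $I$ of $u(k,r)-u(j,r)-\int_j^k\chi\,ds$ is at least $-4A$.

Now fix a large integer $\ell$, and put $j_i=j+i\ell$. Let $\mathcal F_i$ be the partition of $I$ into intervals of length $4^{-j_i}$, and set
$$Z_i=u(j_{i+1},r)-u(j_i,r)-\int_{j_i}^{j_{i+1}}\chi\,ds.$$
Then $|Z_i|=O(A\ell)$, and $\mathbb E(Z_i\mid\mathcal F_i)\ge-4A$ by the first paragraph. Also $Z_i$ varies by $O(A)$ on each interval of $\mathcal F_{i+1}$, because vertical lines over such an interval converge exponentially as $s$ decreases. Choose $\ell$ much larger than $A/\delta$, and apply Azuma's inequality to the variables $\mathbb E(Z_i\mid\mathcal F_{i+1})$. The last incomplete block only affects $C$.
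\end{proof}

The idea of the proof of Theorem \ref{thm:sep} is to consider the subspace spanned by the short classes of small height. By pigeonhole, we may assume that it is still spanned by short classes at a much later level. If it had substantial horizontal holonomy, renormalization would have stretched it.

\begin{proof}[Proof of Theorem \ref{thm:sep}]
Let $J=\lceil6\gen/\epsilon\rceil$ and $B=20\gen$. For $0\le j\le J$ put $L_j=B^j\lfloor T/(10B^J)\rfloor$. Let $r_j$ be the left endpoint of the dyadic interval of length $4^{-(T-L_j)}$ containing $r$. Define
$$W_j(r)=\operatorname{span}\Big\{\gamma\in H_1(X,\Z):\Big|\int_\gamma dy\Big|\le1,\ \|\gamma\|_{T-L_j,r_j}\le4^{L_j}\Big\}.$$
By (F2), these spaces increase with $j$ when $T$ is large. Their dimension is at most $2\gen$. So for some $j<J$ we have $W_j(r)=W_{j+1}(r)$ for all $r$ outside a set of measure $\epsilon/3$. Put $L=L_{j+1}$, $L'=L_j=L/B$, $S=T-L$ and $S'=T-L'$.

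On a dyadic interval $I$ of length $4^{-S}$, with left endpoint $r_I$, the space $W=W_{j+1}$ is constant. Let $w$ be a primitive integral multivector representing $W$, and let $w'$ be the contraction of $w$ with $dx-r_I\,dy$. If $W=0$ there is nothing to prove. By (F3) and Lemma \ref{lem:LD} with $\chi=0$,
\begin{equation}\label{eq:nofall}
\|w'\|_{S',r}\ge2^{-L/10}\|w'\|_{S,r_I}
\end{equation}
for all $r\in I$ outside a proportion $\epsilon/3$. By (F1), we may discard a further set of measure $\epsilon/3$ and assume that $X_{S,r}$ lies in a fixed compact set.

Take an $r$ that has not been discarded. Since $W=W_j(r)$, the space $W$ has a basis of integral classes $\gamma_i$ with $|\int_{\gamma_i}dy|\le1$ and $\|\gamma_i\|_{S',r}\le C4^{L'}$. Their wedge is a nonzero integer multiple of $w$. Hence both $w$ and its contraction $\iota_{dy}w$ have norm at most $C2^{4\gen L'}$ at $(S',r)$. The class $dx_{S',r}=2^{S'}(dx-r\,dy)$ has norm one there, so
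$$2^{S'}\|w'\|_{S',r}\le\|w\|_{S',r}+2^{S'}4^{-S}\|\iota_{dy}w\|_{S',r}\le C2^{4\gen L'}.$$
Together with \eqref{eq:nofall}, this gives
$$2^S\|w'\|_{S,r_I}\le C2^{-(L-L')+L/10+4\gen L'}\le C2^{-0.6L}.$$

The functional $dx_{S,r_I}$ restricted to $W$ has norm $2^S\|w'\|_{S,r_I}/\|w\|_{S,r_I}$. By (F4), this is at most $C2^{-0.6L}$. Any class $\gamma$ as in the theorem lies in $W$. Replacing $r_I$ by $r$ changes its norm by a bounded factor, and changes $\int_\gamma dx_{S,r_I}$ by at most $2^{-S}$. The theorem follows for large $T$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\paragraph{Idea of proof.} Renormalize to a level $S$ at which the trajectories still have a large length $K$. On the renormalized surface, $f$ and $h$ are almost constant along horizontal segments, so locally they are functions of one variable. The correlation becomes an average of one-dimensional correlations, with shifts given by the heights of the endpoints. By Theorem \ref{thm:sep} these heights are spread out. By Cauchy-Schwarz, a large average would make many of their differences large values of $C_r$, contradicting Theorem \ref{thm:large}.

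\begin{proof}[Proof of Theorem \ref{thm:main}]
The projection to $\cE$ is a conditional expectation that commutes with the directional flows. It therefore preserves Lipschitz functions. So we may assume that $f$ and $h$ are Lipschitz and bounded by one. Rotating $X$ by multiples of $\pi/4$, it suffices to show that $\int_0^1|c(r)|\,dr\to0$, where
$$c(r)=\ip{f}{h(\,\cdot+t(r)(r,1))},\qquad t(r)=t/\sqrt{1+r^2}.$$

\emph{Choice of level.} Fix $\epsilon\in(0,1)$, and take $\cK$ from (F1). Take $\delta,L,S$ from Theorem \ref{thm:sep} with $T=\lfloor\log_2t\rfloor$. Let $\eta>0$ be a constant to be chosen in terms of $\epsilon$. Call $r_0$ \emph{good} if
\begin{itemize}
\item $X_{S,r_0}\in\cK$ and the conclusion of Theorem \ref{thm:sep} holds at $r_0$;
\item the set $\{|\tau|\le2^S:|C_{r_0}(\tau)|>\eta\}$ is covered by $2^{L/4}$ unit intervals.
\end{itemize}
Since $L\ge\delta S$, Theorem \ref{thm:large} shows that the good set has measure at least $1-3\epsilon$ for large $t$. It is enough to bound the average of $|c|$ over a dyadic interval $I$ of length $4^{-S}$ containing a good $r_0$. Below, $o(1)$ is uniform in $I$, and $C$ may depend on $\epsilon$ but not on $\eta$.

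On $I$ we have $|t(r)-t(r_0)|\le t4^{-S}=o(1)$, so we may replace $t(r)$ by $t(r_0)$. From now on we use the coordinates of $Y=X_{S,r_0}$. Put $\rho=4^S(r-r_0)$, which ranges over a unit subinterval of $[-1,1]$. The endpoint of the trajectory from $p$ is
$$q=q(p,\rho)=p+K(\rho,1),\qquad K=2^{-S}t(r_0)\asymp2^L.$$
On $Y$, the horizontal derivatives of $f$ and $h$ are $O(2^{-S})$.

\emph{Reduction to one dimension.} Choose $\kappa\in(0,1)$, depending only on $\epsilon$ and $\cK$, so that the $10\kappa$-neighborhood $\mathcal B$ of $\Sigma$ has area at most $\epsilon$, and so that every point outside $\mathcal B$ is the center of an embedded flat disc of radius $10\kappa$. Partition $Y\setminus\mathcal B$ into at most $C$ sets $R_i$ of diameter at most $\kappa$, and pick $q_i\in R_i$. Write points of $R_i$ as $q=q_i+(x(q),y(q))$. Define functions on $\R$ by
$$F_p(y)=f(p+(0,y))\,1_{[0,\kappa]}(y),\qquad H_i(y)=h(q_i+(0,y))\,1_{[-\kappa,2\kappa]}(y).$$

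The flow in direction $(\rho,1)$ preserves area, so
$$c(r)=\int_Y\frac1\kappa\int_0^\kappa f(p+y(\rho,1))\,\overline{h(q+y(\rho,1))}\,dy\,dp+o(1).$$
If $p\notin\mathcal B$ and $q\in R_i$, the inner average equals $\kappa^{-1}\int F_p(y)\overline{H_i(y+y(q))}\,dy+o(1)$. Write $|c|=\omega(\rho)c$ with $|\omega|=1$. Let $\nu_{p,i}$ be the image of the complex measure $\omega(\rho)1_{q\in R_i}\,d\rho$ under $\rho\mapsto y(q(p,\rho))$. The total variations satisfy $\sum_i\|\nu_{p,i}\|\le1$. By Cauchy-Schwarz,
\begin{equation}\label{eq:reduce}
\frac1{|I|}\int_I|c|\le2\epsilon+o(1)+\sqrt{3/\kappa}\int_{Y\setminus\mathcal B}\sum_i\|F_p*\nu_{p,i}\|_{L^2(\R)}\,dp.
\end{equation}

\emph{The heights are spread out.} We claim that $|\nu_{p,i}|$ gives mass at most $C2^{-L/2}$ to every interval of length $2^{-S}$. Suppose that $q=q(p,\rho)$ and $q'=q(p,\rho')$ lie in $R_i$, and that $|y(q)-y(q')|\le2^{-S}$. Let $\gamma$ be the loop that goes from $p$ to $q$ along the first trajectory, from $q$ to $q'$ by way of $q_i$, and back along the second trajectory.

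On $Y$, its vertical holonomy is at most $2^{-S}$, so $|\int_\gamma dy|\le1$ in the coordinates of $X$. Its Hodge norm is at most $C2^L$ by (F4). Its horizontal holonomy on $Y$ is $K(\rho-\rho')+O(1)$. Theorem \ref{thm:sep} now gives $|\rho-\rho'|\le C2^{-L/2}$, which proves the claim.

\emph{Conclusion.} Fix $p\notin\mathcal B$ and $\nu=\nu_{p,i}$. Integrating over an independent point $p'$ gives
$$\int_Y\|F_{p'}*\nu\|_2^2\,dp'=\iint(\kappa-|\tau-\tau'|)_+\,C_{r_0}\big(2^S(\tau'-\tau)\big)\,d\nu(\tau)\,d\bar\nu(\tau').$$
By the claim and the choice of $r_0$, this is at most $\eta+C2^{L/4}2^{-L/2}=\eta+o(1)$.

Now let $p'=p+(a,b)$ with $0\le a,b\le\epsilon^2\kappa$. The functions $F_{p'}(\cdot-b)$ and $F_p$ differ by at most $2\epsilon\sqrt\kappa+o(1)$ in $L^2(\R)$. Averaging over this square of points $p'$, we get
$$\|F_p*\nu\|_2\le2\epsilon\sqrt\kappa\,\|\nu\|+\frac{\sqrt\eta}{\epsilon^2\kappa}+o(1).$$
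So the right side of \eqref{eq:reduce} is at most $6\epsilon+C\sqrt\eta+o(1)$. Choosing $\eta$ small gives $\limsup_{t\to\infty}\int_0^1|c|\le10\epsilon$.
\end{proof}

\section{Proof of Proposition \ref{prop:split} via approximate eigenfunctions}\label{sec:split}

\subsection{Outline of proof}
Let $\Gamma=H^1(X,2\pi\Z)$. Write $n\in\Gamma$ as $n=\xi_n+n^\perp$, where $\xi_n$ is a combination of $dx$ and $dy$, and $n^\perp$ is symplectically orthogonal to both. Put
$$\mu_n=\xi_n(1,0),\qquad\lambda_n=\lambda_n(r)=\xi_n(r,1),\qquad d_n(k)=d_n(k,r)=\|n^\perp\|_{k,r}.$$
The splitting is orthogonal for every Hodge norm on the disc, and $\xi_n=2^{-k}\mu_n\,dx_{k,r}+2^k\lambda_n\,dy_k$. Hence
\begin{equation}\label{eq:pyth}
\|\lambda\,dy-n\|_{k,r}^2=4^{-k}\mu_n^2+4^k(\lambda-\lambda_n)^2+d_n(k)^2.
\end{equation}
When $d_n(k)$ is small, $n$ defines an approximate eigenfunction $e_n$ of the vertical flow on $X_{k,r}$. The proof has three steps.

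\begin{itemize}
\item A fixed nonzero class $n^\perp$ grows for most $r$ (Section \ref{sub:growth}).
\item The coefficient of $f$ on $e_n$ can only increase at a rate proportional to $d_n$ (Section \ref{sub:transport}). Lattice points also come into range because $2^{-k}\mu_n$ decreases, and we have no control on how small $d_n$ is when they do. However, $e_n$ then oscillates horizontally while $f$ does not, so they arrive with almost no coefficient.
\item If $\sigma_r$ looks like an atom at level $k$, that atom is the coefficient of $f$ on some $e_n$ with $d_n(k)$ small (Section \ref{sub:veech}).
\end{itemize}
So atoms come from classes that received their coefficient when $d_n$ was large and then contracted. Section \ref{sub:finish} shows that these carry little mass.

\subsection{Growth of a single class}\label{sub:growth}

We use the following results.
\begin{itemize}
\item The $SL_2(\R)$ orbit closure $\cM$ of $X$ is an affine invariant submanifold, with an ergodic affine probability measure \cite{EM18,EMM}. We regard it as the domain of its proper immersion in the stratum.
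\item For almost every $r$, the orbit $s\mapsto X_{s,r}$ equidistributes for this measure \cite{CE}. The version for shears follows from the one for rotations, since the two kinds of orbit are asymptotic.
\item The absolute part of the tangent bundle of $\cM$ and its Galois conjugates span a flat subbundle $V$ of absolute cohomology that is defined over $\mathbb Q$ \cite{Wri}. The Kontsevich-Zorich cocycle has no zero Lyapunov exponent on $V$ \cite{Fil}.
\end{itemize}
We also write $V\subset H$ for the fiber at $X$. It contains $dx$ and $dy$.

\begin{lemma}\label{lem:growth}
There is $c>0$ such that for every $\eta>0$ there is a compact set $\cK\subset\cM$ with the following properties, where $G(r)=\{k\in\Z_{\ge0}:X_{k,r}\in\cK\}$.
\begin{enumerate}[(a)]
\item For almost every $r$, the complement of $G(r)$ has upper density at most $\eta$.
\item There is $\epsilon_0>0$ such that $k\in G(r)$ and $d_n(k,r)\le\epsilon_0$ imply $n\in V$.
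\item There is $C$ such that for all $v\in V\setminus\{0\}$, all $j\le k$ and every dyadic interval $I$ of length $4^{-j}$, the set of $r\in I$ with
$$\#\big([j,k]\cap\Z\setminus G(r)\big)\le\frac{k-j+1}{10}\qquad\text{and}\qquad\|v\|_{k,r}\le2^{c(k-j)}\|v\|_{j,r}$$
has measure at most $C2^{-c(k-j)}|I|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_0\in\cM$ be regular in the sense of Oseledets. No nonzero $v\in V_{Y_0}$ has constant norm on the Teichm\"uller disc of $Y_0$. By (F3), the nonnegative function $\Delta\log_2\|v\|$ is then not identically zero. By compactness of the projective space of $V_{Y_0}$, a single ball about $Y_0$ contains a point of positivity for every $v$.

Fix a smooth, compactly supported, radial probability density that is positive on this ball. Let $u_v$ be the convolution of $\log_2\|v\|$ with it. Then $u_v-\log_2\|v\|$ is uniformly bounded. The function $Y\mapsto\min_v\Delta u_v(Y)$ is continuous and nonnegative on $\cM$, and positive at $Y_0$. Choose a smooth, compactly supported function $\chi\ge0$ below it, with mean $\bar\chi>0$.

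By the ergodic theorem, for a large integer $R$ there is a relatively compact open set $\mathcal O$ of measure greater than $1-\eta$ on which $\int_0^R\chi(g_sY)\,ds>0.95R\bar\chi$. Put $\cK=\bigcup_{0\le s\le1}g_{-s}\overline{\mathcal O}$. On $\cK$ the same integral is at least $0.9R\bar\chi$, if $R$ is large. Property (a) follows from equidistribution.

For (b), the image of $\Gamma$ in $H/V$ is a lattice. The length of its shortest vector is a positive continuous function on $\cM$, and $n\equiv n^\perp$ modulo $V$.

For (c), the first condition on $r$ gives
$$\int_j^k\chi(X_{s,r})\,ds\ge\frac1R\sum_{i\in G(r)\cap[j,k-R]}\int_i^{i+R}\chi(X_{s,r})\,ds\ge0.8\bar\chi(k-j)-R\bar\chi.$$
Apply Lemma \ref{lem:LD} to $u_v$ with $\delta=\bar\chi/4$. The resulting $c$ depends only on $\chi$ and $\gen$, and not on $\eta$.
\end{proof}

\subsection{Coefficients of approximate eigenfunctions}\label{sub:transport}

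Fix $\cK$. Constants $C$ may now depend on $\cK$ and $f$. Let $k\in G(r)$, and let $\partial_1,\partial_2$ be the horizontal and vertical derivatives on $X_{k,r}$. Using the representatives in (F4), define
$$e_n=\exp\Big(i\int(\xi_n+\alpha_{n^\perp})\Big),\qquad a_n(k)=|\ip f{e_n}|.$$
The function $e_n$ is Lipschitz, and is well defined up to a constant of modulus one because $n\in\Gamma$. If $n^\perp=0$, then $e_n\in\cE$ and $a_n(k)=0$. For Lipschitz $v$ and $F\in L^2(X)$, put
$$\|v\|_{n,k}^2=\|v\|^2+\|dv-iv\,\xi_n\|^2,\qquad b_n[F](k)=\sup\{|\ip Fv|:\|v\|_{n,k}\le1\},$$
where $1$-forms are measured on $X_{k,r}$. Write $b_n=b_n[f]$ and $b_n'=b_n[\partial f/\partial x]$. Finally, put
$$\cN(k)=\{n\in\Gamma:d_n(k)\le1,\ |\mu_n|\le2^k\}.$$

\begin{lemma}\label{lem:bessel}
For $A\ge1$, $k\in G(r)$ and $F\in L^2(X)$, the sum of $b_n[F](k)^2$ over all $n$ with $d_n(k)\le A$ and $|\mu_n|\le2^k$ is at most $C_A\|F\|^2$.
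\end{lemma}

\begin{proof}
Let $\mathcal D=\partial_2-i2^k\lambda_n$, which is skew-adjoint. Then
$$|\ip Fv|=|\ip{(1+\mathcal D)^{-1}F}{(1-\mathcal D)v}|\le\|(1+\mathcal D)^{-1}F\|\,\|v\|_{n,k}.$$
So $b_n[F]^2\le P_k(\lambda_n)$, where $P_k$ is formed from the spectral measure of $F$. By \eqref{eq:pyth} and (F4), only boundedly many of the $n$ in the sum have $2^k\lambda_n$ in any given unit interval. Summing the kernels gives the result.
\end{proof}

\begin{lemma}\label{lem:transport}
Let $j^-<j$ be consecutive elements of $G(r)$, and let $n\in\cN(j)$. Then
$$a_n(j)\le C4^{j-j^-}d_n(j)\,b_n(j)+\begin{cases}a_n(j^-)&\text{if }n\in\cN(j^-),\\ C2^{-j^-}b_n'(j)&\text{otherwise.}\end{cases}$$
\end{lemma}

\begin{proof}
We work on $X_{j,r}$. Write $\alpha,e$ for $\alpha_{n^\perp},e_n$ at level $j$, and $\alpha^-,e^-$ for those at level $j^-$. By (F2) and (F4), both $\alpha$ and $\alpha^-$ are bounded pointwise by $C4^{j-j^-}d_n(j)$.

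Their difference is exact, and the diameter of $X_{j,r}$ is bounded. So after multiplying $e^-$ by a constant of modulus one, $v=e-e^-$ obeys the same pointwise bound. So does $dv-iv\xi_n=ie\alpha-ie^-\alpha^-$. This proves the first case.

Now suppose $n\notin\cN(j^-)$. If $d_n(j^-)>1$, then $d_n(j)\ge2^{-(j-j^-)}$, and the trivial bound $a_n(j)\le Cb_n(j)$ suffices. Otherwise $|\mu_n|>2^{j^-}$. We have
$$\partial_1e=i\big(2^{-j}\mu_n+\alpha(\partial_1)\big)e,\qquad\partial_1f=2^{-j}\,\partial f/\partial x.$$
Integrating by parts gives
$$|\mu_n|\,a_n(j)\le|\ip{\partial f/\partial x}{e}|+2^j|\ip f{\alpha(\partial_1)e}|.$$
Since $\|e\|_{n,j}\le C$ and $\|\alpha(\partial_1)e\|_{n,j}\le Cd_n(j)$, the second case follows.
\end{proof}

\subsection{From atoms to lattice points}\label{sub:veech}

From here on, $P_k$ and $A_k$ are formed from $\sigma_r$.

\begin{lemma}\label{lem:veech}
For every $\epsilon>0$ there are $k_0$ and $c_0>0$ such that the following holds for all large $k$. Suppose that $k$ and $k-k_0$ lie in $G(r)$, that $\lambda\in A_k(\sigma_r,c_0)$, and that $P_k(\lambda)\ge2^{-3k/2}$. Then some $n\in\Gamma$ satisfies
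$$\|\lambda\,dy-n\|_{k,r}\le\epsilon\qquad\text{and}\qquad P_k(\lambda)\le4a_n(k)^2.$$
\end{lemma}

\begin{proof}
We work on $Y=X_{k,r}$. Put $\beta=2^k\lambda$, and define a self-adjoint operator $Z$ by $iZ=\partial_2-i\beta$. Let $u=(1+iZ)^{-1}f$, so that $\|u\|^2=P_k(\lambda)$. We first show that, for any given $\delta>0$, suitable $k_0$ and $c_0$ give
\begin{equation}\label{eq:almost}
\|u(\cdot+(0,y))-e^{i\beta y}u\|\le\delta\|u\|,\qquad\|u(\cdot+(x,0))-u\|\le\delta\|u\|\qquad(|x|,|y|\le1).
\end{equation}

We have
$$\frac1{1+z^2}-\frac1{1+4z^2}\ge\frac{\min(1,z^2)}{2(1+z^2)}.$$
So the hypothesis $\lambda\in A_k$ and the spectral theorem show that, for any function $m$,
\begin{equation}\label{eq:mult}
|m(z)|^2\le A\,\frac{\min(1,z^2)}{1+z^2}\ \text{ for all }z\quad\Longrightarrow\quad\|m(Z)f\|^2\le2Ac_0\|u\|^2.
\end{equation}
Taking $m(z)=(e^{iyz}-1)/(1+iz)$ gives the first half of \eqref{eq:almost}.

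For the second half, choose $\rho<1$ so that no surface in $\cK$ has a saddle connection of length at most $3\rho$. Put $y_0=2^{-k_0}\rho$ and $\ell=2^{k_0}\rho$, and set
$$w(p)=\frac1{y_0}\int_0^{y_0}e^{-i\beta y}f(p+(0,y))\,dy.$$
By \eqref{eq:mult}, $\|w-u\|\le Cy_0^{-1}\sqrt{c_0}\,\|u\|$.

Call $p$ a \emph{cut point} if the upward segment of length $y_0$ from $p$ meets $\Sigma$. Two cut points on a horizontal line are at least $\ell$ apart. Otherwise there would be a path between singular points of $X_{k-k_0,r}$ with nonzero holonomy and length at most $3\rho$.

Between consecutive cut points, $|\partial_1w|\le C2^{-k}$. Thus each horizontal interval of length one ending at a cut point extends to an interval of length $\ell$ on which $w$ varies by at most $C\ell2^{-k}$, and these longer intervals overlap at most twice. It follows that, for $|x|\le1\le\ell$,
$$\|w(\cdot+(x,0))-w\|\le C\ell^{-1/2}\|w\|+C\ell2^{-k}.$$
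Since $\|u\|\ge2^{-3k/4}$, we obtain \eqref{eq:almost} by choosing $k_0$ large, then $c_0$ small, and then $k$ large.

Next put $U=u/\|u\|$. By compactness of $\cK$, we can cover $Y\setminus\Sigma$ by boundedly many open embedded rectangles $R_i$, with horizontal and vertical sides of length between $1/C$ and $1$. Next to a singular point we use rectangles that have it on their boundary. We can arrange that any two rectangles are joined by a chain of bounded length in which consecutive rectangles overlap in area at least $1/C$. We can also arrange that closed chains of this kind carry a basis of $H_1(Y,\Z)$.

Let $y_i$ be a vertical coordinate on $R_i$. By \eqref{eq:almost}, there are constants $z_i$ with $\|U-z_ie^{i\beta y_i}\|_{L^2(R_i)}\le C\delta$. Comparing on overlaps shows that $|z_i|=1+O(\delta)$. It also shows that the periods of $\beta\,dy_k=\lambda\,dy$ over the basis are within $O(\delta)$ of $2\pi\Z$. Hence $\|\lambda\,dy-n\|_{k,r}\le C\delta$ for some $n\in\Gamma$.

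By \eqref{eq:pyth} and (F4), $de_n=i(\beta\,dy_k+O(\delta))e_n$ pointwise. So $U\bar e_n$ is within $O(\delta)$ of a constant in $L^2(R_i)$ for each $i$, and hence in $L^2(Y)$. Therefore $|\ip U{e_n}|\ge1-C\delta$. Finally, $\|Ze_n\|\le C\delta$, so
$$a_n(k)=|\ip{u}{(1-iZ)e_n}|\ge(1-C\delta)\|u\|.$$
The constants in these last three paragraphs depend only on $\cK$, so a small $\delta$ completes the proof.
\end{proof}

\subsection{Completing the proof}\label{sub:finish}

\begin{proof}[Proof of Proposition \ref{prop:split}]
Take $c$ from Lemma \ref{lem:growth}, and put $\kappa=\min(1/10,c/16)$. Let $\eta>0$, and take $\cK$ from that lemma. Call $k$ \emph{regular} for $r$ if
$$\#\big([j,k]\cap\Z\setminus G(r)\big)\le\kappa(k-j+1)\qquad\text{for all }0\le j\le k.$$
A regular $k$ lies in $G(r)$. The irregular $k\le N$ can be covered by disjoint intervals in $[0,N]$ that violate this inequality. So for almost every $r$ they have upper density at most $\eta/\kappa$. If $k$ is regular and $j^-<j\le k$ are consecutive in $G(r)$, then $j-j^-\le2+2\kappa(k-j)$. Hence
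\begin{equation}\label{eq:gap}
4^{j-j^-}\le16\cdot2^{c(k-j)/4}.
\end{equation}

Fix $\Lambda$ with $\sigma_r(|\lambda|>\Lambda)\le\eta$ for all $r$. Fix also a large integer $k_*$ and a small $\epsilon_1\le\min(\epsilon_0,1/2)$, both to be chosen below. Take $k_0,c_0$ from Lemma \ref{lem:veech} applied with $\epsilon_1$.

\emph{Bounding atoms by coefficients.} For $k\in G(r)$, let $M(k)=\sum a_n(k)^2$, the sum being over $n\in\cN(k)$ with $d_n(k)\le\epsilon_1$ and $|\lambda_n|\le\Lambda+1$. All these $n$ lie in $V$.

By \eqref{eq:mass}, the set of $|\lambda|\le\Lambda$ with $P_k(\lambda)<2^{-3k/2}$ has mass $O(\Lambda2^{-k/2})$. If $k$ is large and $k-k_0\in G(r)$, Lemma \ref{lem:veech} assigns a lattice point $n$ to every other $\lambda\in A_k\cap[-\Lambda,\Lambda]$. The points $\lambda$ assigned to a given $n$ lie in an interval of length $2^{-k}$, so by \eqref{eq:mass} their mass is at most $8a_n(k)^2$. Thus
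\begin{equation}\label{eq:atoms}
\sigma_r(A_k)\le\eta+O(\Lambda2^{-k/2})+8M(k).
\end{equation}

\emph{Tracing the coefficients back.} Let $j_*$ be the first element of $G(r)$ that is at least $k_*$. Only finitely many $n\in\cN(j_*)$ have $|\lambda_n|\le\Lambda+1$. Those with $n^\perp=0$ have $a_n=0$. For each $n\in V$ with $n^\perp\ne0$, Lemma \ref{lem:growth}(c) with $j=0$ and the Borel-Cantelli lemma show that $d_n(k)\to\infty$ along regular $k$, for almost every $r$. So, for almost every $r$ and all large regular $k$, no element of $\cN(j_*)$ contributes to $M(k)$.

For each contributing $n$, go back from $k$ through $G(r)$ for as long as $n\in\cN(j)$, applying Lemma \ref{lem:transport} at each step. The process ends with the second case of that lemma, at a step with $j^-\ge k_*$. Now apply Minkowski's inequality in $n$, use Lemma \ref{lem:bessel} for the terms $b_n'$, and use \eqref{eq:gap}. This gives
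\begin{equation}\label{eq:duhamel}
M(k)^{1/2}\le C2^{-k_*}+C\sum_{j\le k}2^{c(k-j)/4}Z_{j,k}(r).
\end{equation}
Here $Z_{j,k}(r)=0$ unless $k$ is regular and $j\in G(r)$, in which case
$$Z_{j,k}(r)^2=\sum_{n\in V\cap\cN(j)}d_n(j)^2\,b_n(j)^2\,1_{\{d_n(k)\le\epsilon_1\}}.$$

\emph{Averaging over directions.} Let $I$ be a dyadic interval of length $4^{-j}$ containing some $r_I$ with $j\in G(r_I)$. On $I$, the quantities $d_n(j)$ and $b_n(j)$ vary by bounded factors. So Lemma \ref{lem:bessel} at $r_I$ shows that $\sum_n\sup_Ib_n(j)^2\le C$, where the sum is over all $n$ that lie in $\cN(j)$ for some $r\in I$.

Fix such an $n\in V$, and consider those $r\in I$ for which $k$ is regular and $d_n(k)\le\epsilon_1$. For all of them, $d_n(j)\le\epsilon_12^{k-j}$ by (F2). By Lemma \ref{lem:growth}(c), they also satisfy $d_n(j)\le2^{-c(k-j)}$, apart from a set of measure $C2^{-c(k-j)}|I|$. Summing over $n$ and $I$, we get
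$$\int_0^1Z_{j,k}^2\,dr\le C\min\big(\epsilon_1^24^{k-j},\,2^{-c(k-j)}\big).$$
So the right side of \eqref{eq:duhamel} has norm in $L^2(dr)$ at most
$$C2^{-k_*}+C\sum_{i\ge0}2^{ci/4}\min\big(\epsilon_12^i,\,2^{-ci/2}\big),$$
for every $k$. The constant $C$ does not depend on $k_*$ or $\epsilon_1$. We can therefore choose them so that this bound is less than $\sqrt\eta$.

For almost every $r$, both \eqref{eq:atoms} and \eqref{eq:duhamel} hold for all $k$ outside a set of upper density $\eta/\kappa+\eta$. For the remaining $k$ we use $\sigma_r(A_k)\le1$. By Fatou's lemma,
$$\limsup_{N\to\infty}\frac1N\sum_{k=0}^{N-1}\int_0^1\sigma_r(A_k)\,dr\le\eta/\kappa+10\eta.$$
Since $\kappa$ does not depend on $\eta$, this proves the proposition.
\end{proof}

\section{Open questions}\label{sec:open}

\begin{question}\label{q:center}
Do large circles equidistribute about every point of every translation surface, including the singular points?
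\end{question}

In Section \ref{sec:main} we slide the starting point a long way along its own trajectory. This is harmless when the starting point is distributed according to area, but it is not possible for a fixed center.

\begin{question}
Does the geodesic flow on $X\times S^1$ have absolutely continuous spectrum on the orthogonal complement of the functions of $\theta$? What is the rate of convergence in Theorem \ref{thm:mix} for smooth functions?
\end{question}

Theorem \ref{thm:mix} says that the Fourier transforms of these spectral measures tend to zero, but our proof gives no rate.

\begin{question}
Is the billiard flow in an irrational polygon mixing?
\end{question}

Weak mixing has recently been proved for irrational triangles \cite{OAI}. Our argument relies on the lattice $\Gamma$ and on recurrence in moduli space, and we know of no substitute for either in that setting.

\end{document}
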